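\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[An inverse theorem for radial projections]{A robust inverse theorem for radial projections in finite spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, with polynomial bounds, the subsets of $\PP^d(\F_{p^h})$ of which a small proportion is strongly compressed by each of many radial projections. Here $d$ and $h$ are fixed, the set may have any size, and the compressed part may depend on the center. The only cause of such compression is concentration on a linear set of the appropriate rank. This gives a finite counterpart of the thin tubes theorems of Orponen, Shmerkin and Wang and of Ren. It also describes the point sets that come within a small power of the Cauchy--Schwarz incidence bound.
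\end{abstract}
\maketitle

\section{Introduction}

Let $\F$ be a field. For $E\subset\PP^d(\F)$ and $y\in\PP^d(\F)$, write $\pi^y(E)$ for the set of lines joining $y$ to the points of $E\setminus\{y\}$. We ask what forces $\pi^y$ to compress $E$, or a part of $E$, for many centers $y$.

In Euclidean space, the answer is concentration near a flat. This is the content of the theorems of Orponen, Shmerkin and Wang \cite{OSW} and of Ren \cite{Ren}. Their results are robust: they show that almost all pairs of points span a tube of small measure, and so they control the projections of subsets that vary with the center.

Lund, Pham and Thu \cite{LPT} began the study of this question over finite fields. They proved \cite[Theorem 1.8]{LPT} that if no line contains more than half of $E$, and $M<|E|/4$, then
\begin{equation}\label{eq:LPT}
\#\{y:|\pi^y(E)|<M\}<4M^2 .
\end{equation}
Subplanes show that this has the right order, and they suggested that it should improve when suitable subfields are absent. Their conjectured bound in terms of the order of the field was proved by Bright, Lund and Pham \cite{BLP}. More recently, Lewko \cite{Lewko} and Miao and Xie \cite{MX} proved the Szemer\'edi--Trotter bound in characteristic $p$, with an additional term $mn/p$ for $n$ points and $m$ lines. This shows that lines are the only obstruction when $M$ is small compared with $p$. For larger sets, Yu \cite{Yu} found the best incidence bound that depends only on $m$, $n$ and $p$. These bounds do not identify the obstructions when $M\geq p$. We identify them over every finite field of bounded degree.

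Let $\F_q\subset\F$ be a subfield, and let $U\subset\F^{d+1}$ be an $\F_q$-subspace of dimension $N\geq2$. The set $L\subset\PP^d(\F)$ of points represented by the nonzero vectors of $U$ is a \emph{linear set} of rank $N$; see \cite{Pol}. We call $q^{N-2}$ its \emph{width}. Every $y\in L$ satisfies
\begin{equation}\label{eq:width}
|\pi^y(L)|\leq\frac{q^{N-1}-1}{q-1}\leq 2q^{N-2}.
\end{equation}
A line has width $1$. Over a prime field, the linear sets are the flats.

In the three theorems below, $\F=\F_{p^h}$, $d\geq 2$, $0<\delta\leq1/2$, $M\geq1$, and
\[K=\delta^{-c},\]
where $c$ is a sufficiently large constant depending only on $d$ and $h$.

\begin{theorem}\label{th:radial}
Let $E,T\subset\PP^d(\F)$ with $|E|,|T|\geq KM$. Suppose that for each $y\in T$ there is a set $E_y\subset E$ with
\[|E_y|\geq\delta|E|\qquad\text{and}\qquad|\pi^y(E_y)|\leq M.\]
Then some linear set of width at most $KM$ contains at least $|E|/K$ points of $E$ and at least $|T|/K$ points of $T$.
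\end{theorem}

Thus the exceptional set has size $O(M)$, in place of the $O(M^2)$ of \eqref{eq:LPT}, unless $E$ concentrates on a linear set of width $O(M)$. By \eqref{eq:width}, the conclusion gives back the hypothesis for a proportion $1/K$ of the centers, with $(1/K,2KM)$ in place of $(\delta,M)$. So the description is exact up to a power of $\delta$.

Flats and subgeometries would not suffice. Let $j\geq2$, let $h>3j$ be prime, and let $\F=\F_p(\alpha)$. Take $U\subset\F^3$ to be the triples of polynomials in $\alpha$ over $\F_p$ of degree less than $j$. The resulting linear set has about $p^{3j-1}$ points and width $p^{3j-2}$. Each line or proper subplane contains a proportion $O(1/p)$ of it, and the whole plane has the much larger width $p^h$.

By Cauchy--Schwarz, $n$ points and $m$ lines have at most $nm^{1/2}+m$ incidences. Bourgain, Katz and Tao \cite{BKT} obtained the first power saving over this bound in prime fields. The next theorem determines when such a saving can fail, in the whole range where $m$ is small compared with $n^2$.

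\begin{theorem}\label{th:inc}
Suppose that $n$ points and $m$ lines of $\PP^d(\F)$, with $1\leq m\leq n^2/K$, have at least $\delta nm^{1/2}$ incidences. Then some linear set of width at most $Km^{1/2}$ contains at least $n/K$ of the points.
\end{theorem}

Both results follow from our main theorem, which accounts for almost all pairs on heavy lines. Given a probability measure $\mu$ on $\PP^d(\F)$, call a line $\ell$ \emph{heavy} if $\mu(\ell)\geq1/M$. Call an ordered pair of distinct points heavy if it spans a heavy line.

\begin{theorem}\label{th:main}
Let $\mu$ be a probability measure on $\PP^d(\F)$ that gives each point mass at most $1/(KM)$. Then there are at most $K$ linear sets $L_i$, each of width at most $KM$, such that the heavy pairs outside $\bigcup_i L_i\times L_i$ have $\mu\times\mu$-measure at most $\delta$.
\end{theorem}

{\bf The method and related work:} Linear sets are known to govern extremal problems in finite geometry. See \cite{BBBSS,Ball} for functions that determine few directions, and \cite{Sziklai} for recent work on the linearity of small blocking sets. Those problems concern sets of about $|\F|$ points under an exact condition. Here the size is arbitrary, and we have information on only a small proportion of the pairs.

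We start from the interpolation argument of Miao and Xie \cite{MX}, as presented in \cite{Yu}, with multiplicities that vary from point to point. Lemma \ref{lem:bezout}, and the division of the factors of the interpolating polynomial according to whether a certain derivation kills them, are also from \cite{MX}. The factors that are killed involve $p$-th powers, and this is the source of the restriction on the characteristic in that work. Our first new step is to extract a $p$-th root and differentiate again, repeatedly. This places the relevant points on a variety of small degree in the coordinates and their Galois conjugates. The second step classifies these varieties. It uses tangent spaces, as in the classical trisecant lemma, together with a stabilizer algebra, as in the linear forms of Kneser's theorem \cite{MZ}.

{\bf What remains open:} Our exponent $c$ depends on $d$ and $h$, and we do not know whether it must. We also do not describe the exceptional sets whose size is between $M^2/|E|$ and $M$.

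\section{Notation and definitions}

We write $A\lesssim B$ if $A\leq\delta^{-C}B$, where $C$ depends only on $d$ and $h$. These exponents do not depend on $c$, which is chosen last. Hence $K$ exceeds each quantity that we show to be $\lesssim1$.

In proving Theorem \ref{th:main}, we may assume that a heavy line exists. It has at least $K$ points, so $p^h+1\geq K$. Therefore \emph{$p$ also exceeds each quantity that we show to be $\lesssim1$}. Since $\mu$ has at least $KM$ atoms, $M\leq p^{hd}$. The pairs of distinct points on a heavy line $\ell$ have measure at least $\mu(\ell)^2/2$, so
\begin{equation}\label{eq:sums}
\sum_{\ell\text{ heavy}}\mu(\ell)^2\leq2,\qquad\sum_{\ell\text{ heavy}}\mu(\ell)\leq2M.
\end{equation}

Let $k$ be the algebraic closure of $\F$, and let $V=k^{d+1}$. Write $v^{(p^j)}$ for the coordinatewise $p^j$-th power of $v\in V$. We index the factors of $V^h$ and of $\PP(V)^h$ by $\Z/h\Z$, and set
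\[\varphi\big((z_j)_j\big)=\big(z_{j-1}^{(p)}\big)_j .\]
We identify $x\in\PP^d(\F)$ with $\hat x=(x^{(p^j)})_j\in\PP(V)^h$. These are exactly the fixed points of $\varphi$, and we call them \emph{rational}. A closed set is \emph{stable} if $\varphi$ maps it onto itself. The degree of a closed set is the sum of the degrees of its components in the Segre embedding. In suitable coordinates on the Segre space, $\varphi$ is the usual Frobenius map over $\F_p$.

We use the following standard facts for closed sets and rational maps of degree $\lesssim1$, in ambient spaces of bounded dimension.
\begin{itemize}
\item[(F1)] Intersections, closures of images, singular loci, and the loci where a differential drops rank have degree $\lesssim1$. This follows from B\'ezout's inequality \cite{Heintz}.
\item[(F2)] A dominant map $X\dashrightarrow Y$ of irreducible varieties is separable, so its differential is generically surjective. Indeed, adding coordinate functions gives a dominant, generically finite map to $Y\times\mathbb A^m$, whose degree is $\lesssim1$ and hence less than $p$.
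\item[(F3)] A closed set of dimension $m$ has $\lesssim p^m$ rational points. If it is stable and irreducible, it has at least $p^m/2$. The lower bound is the Lang--Weil estimate with polynomial dependence on the degree \cite{CM}.
\item[(F4)] The rational points of a closed set are covered by $\lesssim1$ stable irreducible subvarieties of it, each of degree $\lesssim1$. To see this, replace each unstable component $X$ by $X\cap\varphi X$, and induct on the dimension.
\end{itemize}
If $g\mid h$ and $B=g\Z/h\Z$, the same facts hold for $\PP(V)^B$, with $\varphi^g$ and $p^g$ in place of $\varphi$ and $p$. Its rational points again correspond to $\PP^d(\F)$.

If $x,y\in\PP(V)^h$ and $x_j\neq y_j$ for all $j$, let $\ell(x,y)=\prod_j\ell_j$, where $\ell_j$ is the line through $x_j$ and $y_j$. For distinct rational $x$ and $y$, the rational points of $\ell(x,y)$ form the line $xy$ of $\PP^d(\F)$.

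Let $X$ and $Y$ be irreducible of degree $\lesssim1$. A pair $(x,y)\in X\times Y$ is \emph{general} if $\ell(x,y)$ is defined, the points and their images under the maps considered are smooth, and the differentials of these maps have their generic ranks. By (F1), the other pairs lie in a proper closed subset of degree $\lesssim 1$, unless $X=Y$ is a point. By (F2), for a general pair, $Y\cap\ell(x,y)$ is smooth at $y$, of a dimension that does not depend on the pair. The same holds for $X\cap\ell(x,y)$ at $x$. We say that $X$ and $Y$ are \emph{linked} if both dimensions are positive.

\section{Proofs of Theorems \ref{th:radial} and \ref{th:inc}}

In this section we assume Theorem \ref{th:main}. The exponents $c$ in Theorems \ref{th:radial} and \ref{th:inc} are taken large in terms of the one in Theorem \ref{th:main}, on which the implied exponents in this section may depend.

\begin{proof}[Proof of Theorem \ref{th:radial}]
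Let $\nu_E$ and $\nu_T$ be the uniform probability measures on $E$ and $T$. Apply Theorem \ref{th:main} to $\mu=(\nu_E+\nu_T)/2$, with $8M/\delta$ and $\delta/16$ in place of $M$ and $\delta$. A line that is not heavy contains fewer than $\delta|E|/(4M)$ points of $E$. Hence each $y\in T$ forms a heavy pair with at least $3\delta|E|/4-1\geq\delta|E|/2$ points of $E_y$. The heavy pairs thus have $\nu_E\times\nu_T$-measure at least $\delta/2$. Since $\nu_E\times\nu_T\leq4\mu\times\mu$, we get
\[\sum_i\nu_E(L_i)\nu_T(L_i)\geq\delta/4.\]
There are $\lesssim1$ terms, so one of the $L_i$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:inc}]
Let $\mu$ be uniform on the points, and let $M=2m^{1/2}/\delta$. The lines that are not heavy carry at most $\delta nm^{1/2}/2$ incidences. By Cauchy--Schwarz, $\sum\mu(\ell)^2\geq\delta^2/4$ over the heavy lines, so the heavy pairs have measure at least $\delta^2/8$. Theorem \ref{th:main}, with $\delta^2/16$ in place of $\delta$, gives $\sum_i\mu(L_i)^2\geq\delta^2/16$. Again there are $\lesssim1$ terms.
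\end{proof}

\section{Proof of Theorem \ref{th:main}}

Call a point \emph{popular} if the masses of the heavy lines through it sum to at least $\delta/4$. The proof rests on two propositions, which are proved in the last two sections.

\begin{proposition}\label{prop:alg}
There are a closed set $\Sigma\subset\PP(V)^h$ of degree $\lesssim1$ and an integer $e\lesssim1$ such that
\begin{itemize}
\item[(i)] all but $\lesssim M$ popular points lie in $\Sigma$, and
\item[(ii)] each point of $\PP^d(\F)$ is on $\lesssim M$ lines that contain more than $e$ rational points of $\Sigma$.
\end{itemize}
\end{proposition}

Note that (ii) concerns all rational points of $\Sigma$, although $\mu$ may be supported on very few of them.

\begin{proposition}\label{prop:class}
Let $X,Y\subset\PP(V)^h$ be stable, irreducible, of degree $\lesssim1$, and linked. Let $s$ be the dimension of the family $\{\ell(x,y):x\in X\}$ for general $y\in Y$. Then some linear set of width at most $p^s$ contains all but $\lesssim p^s$ rational points of $X\cup Y$.
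\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $R$ be any set of heavy pairs of measure at least $\delta$. We will find a linear set $L$ of width $\lesssim M$ such that $R\cap(L\times L)$ has measure $\gtrsim1$. Applying this repeatedly to the heavy pairs not yet covered proves the theorem.

The heavy pairs with an unpopular member have measure at most $\delta/2$, and any set of $\lesssim M$ points has mass $\lesssim1/K$. By (i) and (F4), there are stable irreducible $X,Y\subset\Sigma$ of degree $\lesssim1$ such that
\begin{equation}\label{eq:XY}
(\mu\times\mu)\big(R\cap(X\times Y)\big)\gtrsim1.
\end{equation}

{\bf Making $X$ and $Y$ linked:} For each heavy pair, $Y\cap\ell(x,y)$ has $\lesssim1$ isolated points. By \eqref{eq:sums}, the heavy pairs for which $y$ is one of them have measure $\lesssim\sum_\ell\mu(\ell)/(KM)\lesssim1/K$. The same holds for $x$.

Suppose that $X$ and $Y$ are not linked. Then the other pairs in \eqref{eq:XY} are not general. So a multihomogeneous polynomial $f(x,y)$ of degree $\lesssim1$, not identically zero on $X\times Y$, vanishes on a set $R_1\subset R\cap(X\times Y)$ of measure $\gtrsim1$.

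The points $x$ for which $f(x,\cdot)$ vanishes on $Y$ lie in a proper closed subset of $X$ of degree $\lesssim1$. If they account for half the measure of $R_1$, replace $X$ by this subset. Otherwise, delete their pairs from $R_1$. By Cauchy--Schwarz, there is an $x_0$ such that the pairs $(x,y)\in R_1$ with $(x_0,y)\in R_1$ have measure $\gtrsim1$. Replace $Y$ by its proper subset $\{f(x_0,\cdot)=0\}$.

In both cases, (F4) lets us keep \eqref{eq:XY} with stable irreducible varieties of smaller total dimension. After at most $2dh$ such steps, $X$ and $Y$ are linked.

{\bf Bounding the width:} By (F3), there is a rational $y\in Y$ such that $(x,y)$ is general for $\gtrsim p^{\dim X}$ rational points $x\in X$. Each such $x$ lies on a component of $X\cap\ell(x,y)$ of dimension $\dim X-s$. So a line through $y$ contains $\lesssim p^{\dim X-s}$ of these points, and they determine $\gtrsim p^s$ lines through $y$.

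For each of these lines, $Y\cap\ell(x,y)$ has a unique component through $y$. It has positive dimension, and it is stable because it is unique. By (F3), the line contains at least $p/2>e$ rational points of $\Sigma$. Now (ii) gives $p^s\lesssim M$.

The linear set $L$ of Proposition \ref{prop:class} therefore has width $\lesssim M$, and the rational points of $X\cup Y$ outside $L$ have mass $\lesssim1/K$. Together with \eqref{eq:XY}, this completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:alg}}

Choose a generic linear map $(\rho_1,\rho_2,\rho_3):V\to k^3$. To $x\in\PP^d(\F)$ we attach the line
\[l_x=\{(a,b)\in k^2:b=\theta_xa+\eta_x\},\qquad \theta_x=-\frac{\rho_1(x)}{\rho_2(x)},\quad\eta_x=-\frac{\rho_3(x)}{\rho_2(x)}.\]
Since $k$ is infinite, we can arrange that the slopes $\theta_x$ are defined and distinct, and that three lines $l_x$ are concurrent only if the three points are collinear. Each line $\ell$ of $\PP^d(\F)$ then gives a point $v_\ell\in k^2$, and $v_\ell\in l_x$ if and only if $x\in\ell$.

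The \emph{height} of a polynomial is its total degree in $a$ and $b$. For $f\in k[a,b,\theta]$, let
\[S(f)=\{x\in\PP^d(\F):f(a,\theta_xa+\eta_x,\theta_x)=0\text{ in }k[a]\}.\]
Put $\nabla=\partial_a+\theta\partial_b$ and $\eta=b-a\theta$. Then $S(fg)=S(f)\cup S(g)$ and $S(f)\subset S(\nabla f)$. The operator $\nabla$ lowers the height, and raises the degree in $\theta$ by at most one.

\begin{lemma}[\cite{MX}]\label{lem:bezout}
If $f_1,f_2$ are coprime, with heights $D_1,D_2$ and degrees $e_1,e_2$ in $\theta$, then $|S(f_1)\cap S(f_2)|\leq D_1e_2+D_2e_1$.
\end{lemma}
\begin{proof}
This is clear if $e_1=e_2=0$. Otherwise, the resultant with respect to $\theta$ is nonzero, has degree at most $D_1e_2+D_2e_1$, and vanishes on $l_x$ for each $x$ in the intersection.
\end{proof}

\begin{lemma}\label{lem:kernel}
If $\nabla f=0$, and $f$ has height at most $D$ and degree at most $e$ in $\theta$, then
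\[f=\sum_{i+j\leq e}c_{ij}(a,b)^p\,\theta^i\eta^j,\qquad c_{ij}\in k[a,b],\quad\deg c_{ij}\leq D/p.\]
\end{lemma}
\begin{proof}
In the variables $a,\theta,\eta$, the operator $\nabla$ is $\partial_a$. Hence $f\in k[a^p,\theta,\eta]$. As $\eta^p=b^p-a^p\theta^p$, we can write $f=\sum_{j<p}c_j(a^p,b^p,\theta)\eta^j$. Expand the powers of $\eta$, and sort the terms by the exponents of $a$ and $b$ modulo $p$. This shows that $c_jb^j$ and $c_j(-a\theta)^j$ are sums of terms of $f$, which gives both degree bounds.
\end{proof}

\subsection{Descent by Frobenius}

A \emph{system} is a finite set $\mathcal R$ of polynomials $\Omega(a,b;z)$, where $z\in V^h$, that are multihomogeneous in $z_0,\dots,z_{h-1}$ of a common multidegree. Its degree is the total degree in $z$, and its height is the largest height of a member. Let $S(\mathcal R)$ be the set of $x\in\PP^d(\F)$ such that $\Omega(a,b;\hat x)$ vanishes on $l_x$ for every $\Omega\in\mathcal R$.

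We will use the following way of \emph{taking roots}. Suppose that $f_1,\dots,f_r$ satisfy the hypotheses of Lemma \ref{lem:kernel}, and that $m_1,\dots,m_r$ are monomials in $z$ of the same multidegree. Consider the condition
\begin{equation}\label{eq:cond}
\sum_t f_t(a,b,\theta_x)\,m_t(\hat x)=0\quad\text{on }l_x.
\end{equation}
On $l_x$ we have $b-a\theta_x=\eta_x$. Insert the expressions of Lemma \ref{lem:kernel} and multiply by $\rho_2(x)^e$. The left side becomes a polynomial in $a^p$, $b^p$ and $\hat x$. Since $\hat x_j=\hat x_{j-1}^{(p)}$, it is the $p$-th power of a polynomial $\Omega(a,b;\hat x)$. Thus \eqref{eq:cond} says that $x\in S(\{\Omega\})$. The height of $\Omega$ is at most $D/p$, its degree is $e+\deg m_t$, and its multidegree depends only on $e$ and that of the $m_t$.

\begin{lemma}\label{lem:step}
Let $\mathcal R$ be a system of degree $\lesssim1$ and height $H$. There are a system $\mathcal R'$ of degree $\lesssim1$ and height $\lesssim H/p$, and a nonzero $\Pi\in k[a,b,\theta]$ of height $\lesssim H$ and degree $\lesssim1$ in $\theta$, such that
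\[S(\mathcal R)\subset S(\mathcal R')\cup S(\Pi)\qquad\text{and}\qquad|S(\mathcal R')\setminus S(\mathcal R)|\lesssim H.\]
\end{lemma}
\begin{proof}
We may assume that $\mathcal R$ has a nonzero member. Let $m=(m_1,\dots,m_r)$ list the monomials of its multidegree, so $r\lesssim1$. Regard each $\Omega\in\mathcal R$ as a vector in $k[a,b]^r$. Let $W$ be the span over $k(a,b,\theta)$ of all the vectors $\nabla^j\Omega$. It is closed under $\nabla$. The spans of the derivatives of order at most $j$ increase strictly until they reach $W$, so $W$ has a basis of vectors $\nabla^j\Omega$ with $j<r$.

Let $Q$ be the matrix whose rows are this basis. Write its maximal minors as $\Pi\Delta_I$, where the polynomials $\Delta_I$ have no common factor. Both $\Pi$ and the $\Delta_I$ have height at most $rH$ and degree at most $r^2$ in $\theta$.

The vector $\Delta=(\Delta_I)$ spans the top exterior power of $W$, so $\nabla\Delta=\lambda\Delta$ for some $\lambda\in k(a,b,\theta)$. Since the $\Delta_I$ have no common factor, $\lambda$ is a polynomial. Since $\nabla$ lowers the height, $\lambda=0$. Hence $\nabla\Delta_I=0$ for all $I$.

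Suppose that $\Delta_I\neq0$, and let $Q_I$ be the corresponding square submatrix. By Cramer's rule, the rows of $\operatorname{adj}(Q_I)Q$ are $\Pi g_{I,t}$, for $t\in I$, where each entry of $g_{I,t}$ is $0$ or $\pm\Delta_J$ for some $J$. The vector $g_{I,t}$ has $\Delta_I$ in position $t$, and zeros in the other positions of $I$. Consequently,
\begin{equation}\label{eq:cramer}
\Delta_I\,\Omega=\sum_{t\in I}\Omega_t\,g_{I,t}\qquad(\Omega\in\mathcal R).
\end{equation}
Let $\mathcal R'$ be obtained by taking roots in all the conditions
\[g_{I,t}(a,b,\theta_x)\cdot m(\hat x)=0\quad\text{on }l_x,\]
with $D=rH$ and $e=r^2$. It has the stated degree and height.

Let $x\in S(\mathcal R)$. Differentiating along $l_x$, we see that each row of $Q$, evaluated at $\theta=\theta_x$, annihilates $m(\hat x)$ on $l_x$. So does each $\Pi g_{I,t}$, and hence $x\in S(\Pi)\cup S(\mathcal R')$.

Conversely, let $x\in S(\mathcal R')$. By \eqref{eq:cramer}, either $x\in S(\mathcal R)$ or $x\in S(\Delta_I)$ for every $I$. Two generic linear combinations of the $\Delta_I$ are coprime. By Lemma \ref{lem:bezout}, the second case holds for at most $2r^3H$ points.
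\end{proof}

\begin{lemma}\label{lem:descent}
Let $G\in k[a,b,\theta]$ be irreducible, of height $D\lesssim M$ and of degree $\lesssim1$ in $\theta$. Then $S(G)$ differs in $\lesssim M$ points from the set of rational points of a closed set of degree $\lesssim1$.
\end{lemma}
\begin{proof}
If $D=0$, then $|S(G)|\leq1$. If $\nabla G\neq0$, then $G$ and $\nabla G$ are coprime, and Lemma \ref{lem:bezout} gives $|S(G)|\lesssim M$. In these cases, take the empty set.

Otherwise, taking roots gives a system $\mathcal R_1$ of height at most $D/p$ with $S(\mathcal R_1)=S(G)$. Apply Lemma \ref{lem:step} to $\mathcal R_i$ to get $\mathcal R_{i+1}$ and $\Pi_i$, for $i=1,\dots,hd$. Each $\mathcal R_i$ has degree $\lesssim1$, and both $\mathcal R_i$ and $\Pi_i$ have height $\lesssim D/p^i$.

In particular, the height of $\Pi_i$ is less than $D$, so $\Pi_i$ is coprime to $G$. By Lemma \ref{lem:bezout}, $|S(G)\cap S(\Pi_i)|\lesssim M$. Thus each step loses $\lesssim M$ points of $S(G)$, and gains $\lesssim M$ new points. Finally, $\mathcal R_{hd+1}$ has height $\lesssim M/p^{hd+1}\leq1/p$, and so has height zero. Its members are polynomials in $z$ alone, and they define the required closed set.
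\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Proposition \ref{prop:alg}]
Let $e=\lceil512\delta^{-2}\rceil$ and $D=\lceil\delta eM/4\rceil-1$. For each heavy line $\ell$, put $n_\ell=\lceil eM\mu(\ell)\rceil$, so that $e\leq n_\ell\leq2eM\mu(\ell)$. We look for a nonzero $G$ of height at most $D$ and degree at most $e$ in $\theta$ such that
\begin{equation}\label{eq:interp}
t^{n_\ell}\ \text{ divides }\ G\big(v_\ell+t(1,\theta),\theta\big)\quad\text{in }k[t,\theta]
\end{equation}
for each heavy $\ell$. The coefficient of $t^i$ has degree at most $e+i$ in $\theta$. By \eqref{eq:sums}, the number of linear conditions is at most
\[\sum_\ell n_\ell(e+n_\ell)\leq2\sum_\ell n_\ell^2\leq16e^2M^2.\]
The number of unknowns is $(e+1)\binom{D+2}{2}>\delta^2e^3M^2/32\geq16e^2M^2$, so $G$ exists.

If $x$ is popular, then \eqref{eq:interp} gives $G(a,\theta_xa+\eta_x,\theta_x)$ at least $\delta eM/4>D$ zeros, counted with multiplicity. Hence $x\in S(G)$. Now remove from $G$ all its factors that lie in $k[a,b]$. This removes at most $D$ points from $S(G)$, and leaves at most $e$ irreducible factors. Let $\Sigma$ be the union of the closed sets that Lemma \ref{lem:descent} gives for these factors. Its set of rational points differs from $S(G)$ in $\lesssim M$ points, which proves (i).

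Fix $x\in\PP^d(\F)$. If a line $\ell$ contains more than $e$ points of $S(G)$, then $G(v_\ell,\theta)$ has more than $e$ roots. So all coefficients of $G$, as a polynomial in $\theta$, vanish at $v_\ell$. These coefficients have no common factor, so one of them does not vanish identically on $l_x$. Hence at most $D$ such lines pass through $x$. In addition, $\lesssim M$ lines through $x$ contain a rational point of $\Sigma$ outside $S(G)\cup\{x\}$. This proves (ii), with $e+1$ in place of $e$.
\end{proof}

\section{Proof of Proposition \ref{prop:class}}

We represent a point of $\PP(V)^h$ by a \emph{lift} in $V^h$, and we also write $\ell_j$ for the plane in $V$ spanned by $x_j$ and $y_j$. The algebra $k^h$ acts coordinatewise on
\[\mathcal N=\bigoplus_jV/\ell_j.\]
For a set $J$ of indices, $1_J\in k^h$ is its indicator vector. Let $A_x\subset\mathcal N$ be the image of the tangent space, at the lift $x$, to the variety of all lifts of points of $X$. Define $A_y$ in the same way from $Y$. Changing the lift of $x$ multiplies $A_x$ by an invertible element of $k^h$. For a general pair, $\dim A_x=s$ by (F2).

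The map $\varphi$ is a homeomorphism that preserves $X$ and $Y$ and shifts the indices. So any set or partition of indices that is determined by a general pair is invariant under the shift.

\subsection{Finding the subfield}

Let $\mathcal L$ be the closure of the family of all $\ell(x,y)$ in the product of the Grassmannians, and fix a general pair. The tangent space to $\mathcal L$ at $\ell=\ell(x,y)$ lies in $\bigoplus_j\operatorname{Hom}(\ell_j,V/\ell_j)$. By (F2), it is
\begin{equation}\label{eq:tangent}
T_\ell\mathcal L=\{u:u(x)\in A_x,\ u(y)\in A_y\}.
\end{equation}
Let $\Gamma$ be the component of $Y\cap\ell$ through $y$. A general point of $\Gamma$ has a lift $y'=y+\tau x$ with $\tau\in k^h$. The pair $(x,y')$ is also general and determines the same $\ell$, so \eqref{eq:tangent} holds with $y'$ in place of $y$. Given $\alpha\in A_x$, we can therefore choose $u\in T_\ell\mathcal L$ with $u(x)=\alpha$ and $u(y')=0$. Then $u(y)=-\tau\alpha$. This proves that
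\begin{equation}\label{eq:tau}
\tau A_x\subset A_y.
\end{equation}

Since $X$ and $Y$ are linked, some coordinate of $\tau$ is nonconstant on $\Gamma$. By shift invariance, all of them are, so a general $\tau$ is invertible. Thus $\dim A_x\leq\dim A_y$, and equality holds by symmetry. After changing the lift of $x$, we may assume that $A_x=A_y=A$.

If $s=0$, then $\mathcal L$ is a point. All rational points of $X\cup Y$ then lie on one line, which is a linear set of width $1$. So assume that $s>0$.

The set $\{\tau\in k^h:\tau A\subset A\}$ is a subalgebra of $k^h$ containing $1$. Hence it consists of the vectors that are constant on the blocks of a partition of $\Z/h\Z$. By shift invariance, the blocks are the cosets of a subgroup $B=g\Z/h\Z$, where $g\mid h$. The space $A$ is the direct sum of its projections to the $g$ blocks, and these have equal dimensions. Write $A_B$ for the projection to $B$, and put $q=p^g$. Then $q^{\dim A_B}=p^s$, and
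\begin{equation}\label{eq:indec}
\tau\in k^B\text{ and }\tau A_B\subset A_B\quad\Longrightarrow\quad\tau\text{ is a scalar}.
\end{equation}

By \eqref{eq:tau}, the projection of $\Gamma$ to $\PP(V)^B$ is the curve
\[\gamma=\{(y_j+tx_j)_{j\in B}:t\in\PP^1\}.\]
This curve passes through the projection of $x$. So the projection of $X$ is contained in that of $Y$. By symmetry, they are the same variety $Z\subset\PP(V)^B$, which is stable under $\varphi^g$.

From now on we use only the indices in $B$. For a general pair $(x,y)\in Z\times Z$, the tangent spaces of $Z$ have image $A_B$ by (F2). Apply the argument for \eqref{eq:tau} to $Z$, and use \eqref{eq:indec}. It follows that $\gamma$ is the unique component of $Z\cap\ell(x,y)$ through $y$. In particular,
\[\dim Z=\dim A_B+1.\]

\subsection{Finding the subspace}

By (F3), we can fix a rational $y\in Z$ that belongs to a general pair. Choose its lift to be fixed by $\varphi^g$. Write $V=ky_j\oplus V_j'$, and identify the tangent space $T=T_yZ$ with a subspace of $\bigoplus_{j\in B}V'_j$.

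A general $x\in Z$ has a lift $\tilde x$ such that $y+t\tilde x$ represents a point of $Z$ for all $t$. Since $\gamma$ is unique, this lift is unique up to a scalar. It depends rationally on $x$, because it is read off from the tangent line to $Z\cap\ell(x,y)$ at $y$. Let $U\subset V^B$ be the closure of the set of these lifts. Then $U$ is an irreducible cone of degree $\lesssim 1$, it is stable under $\varphi^g$, and $\PP(U)\dashrightarrow Z$ is birational. Moving $x$ along $\gamma$ shows that $U+ky=U$.

\begin{lemma}\label{lem:linear}
The cone $U$ is a linear subspace.
\end{lemma}
\begin{proof}
Write $\tilde x_j=\xi_j+\psi_jy_j$, with $\xi_j\in V_j'$. Then $\xi\in T$ is tangent to $\gamma$. After subtracting a multiple of $y$, we may assume that $\psi_0=0$. The vector $\xi$ determines the lines $\ell_j$, hence $\gamma$, hence all the $\psi_j$. Since $U/ky$ and $T$ have the same dimension, (F2) shows that the projection $U/ky\to T$ is birational. So the $\psi_j$ are rational functions on $T$, homogeneous of degree one. It is enough to show that they have no poles.

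Suppose that one of them has a pole along an irreducible hypersurface $P\subset T$. Let $J$ be the set of $j\in B$ for which $\psi_j$ has no pole along $P$. Then $0\in J$ and $J\neq B$. For general $\xi\in T$ and $t\in k$, the point
\[\left(y_j+\frac{t}{1+t\psi_j(\xi)}\,\xi_j\right)_{j\in B}\]
lies in $Z$. Specialize $\xi$ to a general point of $P$. The coordinates outside $J$ become $y_j$. As $t$ varies, we get a curve in $Z$ through $y$ with tangent vector $1_J\xi$. Hence the subspace
\[T'=\{\xi\in T:1_J\xi\in T\}\]
contains $P$, and so has codimension at most one in $T$.

For general $x$, the kernel of the surjection $T\to A_B$ is the tangent line to $\gamma$, which is spanned by a general vector of $T$. Therefore $T'$ also maps onto $A_B$. It follows that $1_JA_B\subset A_B$, which contradicts \eqref{eq:indec}.
\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{prop:class}]
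The map $v\mapsto(v^{(p^j)})_{j\in B}$ is $\F_q$-linear, and it identifies $\F^{d+1}\otimes_{\F_q}k$ with $V^B$. Under this identification, $\varphi^g$ is the Frobenius map over $\F_q$. By Lemma \ref{lem:linear} and the stability of $U$, we have $U=U_0\otimes k$ for an $\F_q$-subspace $U_0\subset\F^{d+1}$. Its dimension is
\[N=\dim Z+1=\dim A_B+2.\]
So the linear set $L$ defined by $U_0$ has width $q^{N-2}=p^s$.

The inverse of the birational map $\PP(U)\dashrightarrow Z$ is defined over $\F_q$. Outside a proper closed subset of $Z$ of degree $\lesssim1$, it sends each rational point to a lift of that point in $U_0$. By (F3), all but $\lesssim q^{\dim Z-1}=p^s$ rational points of $Z$ belong to $L$. Every rational point of $X\cup Y$ is, as a point of $\PP^d(\F)$, a rational point of $Z$. This proves the proposition.
\end{proof}

\end{document}
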